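# Subquadratic Memory with Polynomially Many Queries in Exact Value Zeroth-Order Convex Optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

The number of exact function values needed to minimize a Lipschitz convex function on the $d$-dimensional unit ball is now known to be $\widetilde\Theta(d\min\{d,\epsilon^{-2}\})$. The two branches are attained with very different amounts of memory. Two-point methods store $O(d)$ numbers but make a number of queries polynomial in $1/\epsilon$. Cutting-plane methods depend only on $\log(1/\epsilon)$ but store $\Omega(d^2)$ numbers.

We show that polynomial query complexity at high accuracy does not require quadratic memory for two broad classes: convex functions with Lipschitz Hessian, and maxima of arbitrarily many affine functions with rational coefficients. Let $\Lambda$ bound the derivatives in the first case, and the size and common denominator of the coefficients in the second. Put $L=\lceil\log_2(d\Lambda/\epsilon)\rceil$. We give a randomized algorithm that finds an $\epsilon$-suboptimal point using
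$$
(dL)^{O(1)}\ \text{function values}\qquad\text{and}\qquad O\big(d^{5/3}L^2\log^3 d\big)\ \text{bits}.
$$
No bound on a condition number is assumed. The algorithm never stores its preconditioner. It stores a few random subspaces and recomputes the preconditioner from the oracle whenever it is needed. The main estimate shows that a random $k$-dimensional section of a convex body reveals curvature in about $k^2$ directions.

## 1 Introduction

Zeroth-order methods are often chosen because they save space. A two-point method keeps one iterate and one random direction, which is a main reason for its use in large-scale learning (Malladi et al., 2023). It needs $O(d\epsilon^{-2})$ values to minimize a Lipschitz convex function (Shamir, 2017).

Zhang, Zhang, Qi and Lin (2026) proved that this count is optimal, up to a logarithm, when $\epsilon\ge d^{-1/2}$. They also proved a lower bound of $\widetilde\Omega(d^2)$ at smaller $\epsilon$, matching the algorithm of Protasov (1996). That algorithm gives up the saving in space: like other cutting-plane methods, it maintains the shape of a $d$-dimensional convex body. This leads to the following question.

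> ***Can a convex function be minimized with $\mathrm{poly}(d,\log(1/\epsilon))$ queries by an algorithm that has no room for a $d\times d$ matrix?***

The question belongs to the program of memory–query tradeoffs proposed by Woodworth and Srebro (2019), and it is just as meaningful for gradient oracles. The available evidence suggests a negative answer. Recursive cutting-plane methods reduce memory by a factor $p$ at a query cost exponential in $p$ (Blanchard, Zhang and Jaillet, 2023b). For feasibility with a separation oracle, deterministic algorithms with subquadratic memory need a power of $1/\epsilon$ queries (Blanchard, 2024).

We prove that the answer is positive for functions with Lipschitz Hessian and for rational polyhedral functions. The regularity parameter enters only through its logarithm, and the number of affine pieces may be exponential in $d$.

The algorithm uses the oracle as storage. A preconditioner that is a sum of polynomially many Hessians can be recomputed entry by entry, provided the points at which those Hessians are taken have short descriptions. Linear systems in such a matrix can then be solved in nearly linear space.

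The difficulty is that useful points are drawn from a Gaussian adapted to the previous preconditioner. Storing $d$ of them takes quadratic memory. Regenerating them calls the previous preconditioner recursively, at a cost exponential in the number of updates.

We store only $k$ Gaussian vectors and sample in their span. For a general field of positive semidefinite matrices, this can reveal only $k$ directions, as the field $z\mapsto zz^\top$ shows. Hessians behave better because their Hermite coefficients are symmetric tensors. Combining this symmetry with positivity, we show that $k\approx d^{1/3}$ stored vectors are worth about $d^{2/3}$ independent samples. Each update then either raises the log-determinant of the preconditioner by about $d^{2/3}$, or reduces a Gaussian average by a relative amount of about $d^{-1/3}$. Thus about $d^{1/3}$ updates suffice, and about $d^{2/3}$ vectors are stored in total.

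### 1.1 Our Contributions

- We give an algorithm with polynomial query complexity and $\widetilde O(d^{5/3})$ memory for both classes. To our knowledge, it is the first with memory $d^{2-\Omega(1)}$ and $\mathrm{poly}(d,\log(1/\epsilon))$ queries for either class, even with gradient access.
- We prove a concentration inequality for the Hessian of a squared gauge averaged over a random subspace. It rests on a bound for the fourth Hermite level in terms of the second.

The result does not cover every Lipschitz convex function. Such a function is uniformly $\epsilon$-close to a member of either class with $\Lambda=\mathrm{poly}(d/\epsilon)$, but its oracle does not supply an oracle for the approximation. The degree of our query bound is large, and we do not claim that the exponent $5/3$ is optimal.

## 2 Related Work

**Zeroth-order optimization.** Nearly quadratic query bounds at high accuracy are due to Protasov (1996) and Lee, Sidford and Vempala (2018). Matching lower bounds were obtained by Kerger (2026) for deterministic algorithms, by Zhang et al. (2026) for randomized algorithms, and by Vempala (2026) for membership oracles. These results do not restrict memory.

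**Memory lower bounds.** Marsden, Sharan, Sidford and Valiant (2022) showed that optimal first-order query complexity needs superlinear memory. Blanchard, Zhang and Jaillet (2023a) and Chen and Peng (2023) extended this to nearly quadratic memory. Their query lower bounds are fixed polynomials in $d$, so they are consistent with our theorem. The separation oracle of Blanchard (2024) chooses its cuts adversarially and gives no access to the curvature that we use.

**Techniques.** Building a precision matrix from Gaussian averages of Hessians follows the bandit Newton method of Lattimore and György (2023). Balancing two potentials at a cube root resembles the argument of Christiano et al. (2011). Our linear algebra uses classical modular computation of determinants. Wiedemann (1986) and Liu, Nguyen and Yang (2025) give much faster small-space solvers. Lemma 9 is in the spirit of the level inequalities for monotone functions (Talagrand, 1996; Keller and Kindler, 2013). Its proof iterates the noncommutative Khintchine inequality, as in Haagerup and Pisier (1993).

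**Basic notation.** We write $B$ for the Euclidean unit ball in dimension $d\ge2$, $Z$ for a standard Gaussian vector, and $\lambda=\log(ed)$. The symbols $|\cdot|$, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_p$ denote the Euclidean, operator, Frobenius and $L^p$ norms. Constants $c,C>0$ and those in $O(\cdot)$ are universal.

## 3 Problem Setup

### 3.1 Algorithms and Complexity Measures

**Algorithms.** We use the memory model of Marsden et al. (2022) with a value oracle. An $m$-bit algorithm has a state in $\{0,1\}^m$ and a read-only random string $\omega$. Each query $x\in B$ is a function of the state and $\omega$. The next state is a function of the current state, $\omega$ and $f(x)$. The output is a function of the final state and $\omega$.

**Function classes.** Fix an integer $\Lambda\ge2$.

- $\mathcal S_\Lambda$ consists of the convex $C^2$ functions on $B$ for which $|f|$, $|\nabla f|$, $\|\nabla^2f\|$ and the Lipschitz constant of $\nabla^2 f$ are at most $\Lambda$.
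- $\mathcal P_\Lambda$ consists of the functions $f(x)=\max_i(\langle a_i,x\rangle+b_i)$ with $(a_i,b_i)\in\Lambda^{-1}\mathbb Z^{d+1}$ and $|a_i|+|b_i|\le\Lambda$.

The algorithm knows the class, $\Lambda$ and $\epsilon\in(0,1/2]$. We put $f^\star=\min_Bf$ and $L=\lceil\log_2(d\Lambda/\epsilon)\rceil$.

### 3.2 Gauges and Their Hessians

Let $n$ be the gauge of a convex body with the origin in its interior. Call $n$ *admissible* if it is $C^2$ away from the origin or is polyhedral. Put $h=n^2$, and let $H$ be the Hessian of $h$, a positive semidefinite matrix measure. For $z,\delta\in\mathbb R^d$, we also define a matrix measure $\mathsf H_{z,\delta}$ on $[0,1]$.

- In the smooth case, $H$ has a bounded density $H(y)$, and $\mathsf H_{z,\delta}(ds)=H(z+s\delta)\,ds$.
- In the polyhedral case, $H$ has volume density $2\nabla n\nabla n^\top$. It also has surface density $2nJJ^\top/|J|$ on each wall across which $\nabla n$ jumps by $J$. The measure $\mathsf H_{z,\delta}$ has density $2\nabla n\nabla n^\top$ along $z+s\delta$, and an atom $2nJJ^\top/|\langle J,\delta\rangle|$ at each wall crossing.

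A change of variables gives, for almost every $\delta$ and every Borel $\Phi\ge0$,
$$
\iint\Phi(z,s)\,\mathsf H_{z,\delta}(ds)\,dz=\int_0^1\!\!\int\Phi(y-s\delta,s)\,H(dy)\,ds. \tag{1}
$$
In both cases $H$ scales under dilations as Lebesgue measure does.

Let $\bar H=\mathbb E[\nabla h(Z)Z^\top]$ be the Gaussian average of $H$, and put $\phi=\|\bar H\|_F$. Euler's identity gives $\operatorname{tr}\bar H=2\,\mathbb Eh(Z)$.

For $G\in\mathbb R^{d\times k}$, define the *section Hessian*
$$
H_G=\mathbb E_{t,t'}\,\mathsf H_{Gt,Gt'}([0,1]),
$$
where $(t,t')$ is a uniformly random orthonormal pair in $\mathbb R^k$. This is a full $d\times d$ matrix. In the smooth case, homogeneity gives $H_G=\mathbb E_tH(Gt)$.

## 4 Main Results

The first result is geometric.

**Theorem 1 (Concentration of section Hessians).** *Let $n$ be admissible with $\frac12\le\mathbb Eh(Z)\le8$. Let $G$ be a standard Gaussian $d\times k$ matrix with $k\ge8$. Then $\mathbb EH_G=\bar H$, and*
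$$
\mathbb E\|H_G-\bar H\|_F^2\le C\Big(\frac{\lambda^2\phi}{k}+\frac1{k^2}\Big),\qquad
\operatorname{Var}(\operatorname{tr}H_G)\le\frac C{k^2}.
$$

If $\bar H$ is spread evenly over $\rho$ directions, then $\phi\asymp\rho^{-1/2}$. A section of dimension $C\lambda^2\sqrt\rho$ therefore recovers $\bar H$ to small relative error.

**Theorem 2 (Polynomial queries in subquadratic memory).** *For each of $\mathcal S_\Lambda$ and $\mathcal P_\Lambda$, there is a randomized algorithm with $O(d^{5/3}L^2\log^3d)$ bits of memory that makes $(dL)^{O(1)}$ value queries. For every $f$ in the class, it returns $x\in B$ with $f(x)\le f^\star+\epsilon$ with probability at least $2/3$.*

**Corollary 3 (High-accuracy regime).** *Fix $0<\alpha<1/6$. If $\Lambda/\epsilon\le2^{d^\alpha}$, then $d^{O(1)}$ queries and $\widetilde O(d^{5/3+2\alpha})=d^{2-\Omega(1)}$ bits suffice.*

The table compares the available guarantees.

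| Method | Queries | Memory, up to powers of $L$ |
|---|---|---|
| Two-point (Shamir, 2017) | $O(d\Lambda^2/\epsilon^2)$ | $d$ |
| Cutting planes (Lee et al., 2018) | $d^2L^{O(1)}$ | $d^2$ |
| Recursive cutting planes, with gradients (Blanchard et al., 2023b) | $(CdL/p)^p$ | $d^2/p$ |
| Theorem 2 | $(dL)^{O(1)}$ | $d^{5/3}$ |

## 5 Proofs of the Main Results

We first describe the algorithm and deduce Theorem 2 from Theorem 1 and four supporting statements. Their proofs follow in Sections 5.1–5.4 and Appendix A.

By decreasing $\epsilon$, we may assume that $L$ exceeds a large universal constant. For sufficiently large constants $C_1,C_2$, set
$$
r=\lceil d^{1/3}\rceil,\quad k=\lceil C_1\lambda^2r\rceil,\quad Q=\lceil C_2r\lambda L\rceil,\quad R=(dL)^{12},\quad \zeta=R^{-2}/5 .
$$
Then $Q\le dL^2$ and $R\le2^{O(L)}$.

**Removing the constraint.** Put $\gamma=\epsilon/(2\Lambda)$. In the smooth case, let
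$$
F(x)=f(x)+4\Lambda\gamma^{-3}(|x|^2-1+\gamma)_+^3\qquad(x\in B).
$$
In the polyhedral case, let $F=f$ on a fixed polytope between $(1-\gamma)B$ and $B$, described by inequalities with $O(L)$-bit integer coefficients. Such a polytope is obtained by taking normals from a fine grid. In both cases put $F=+\infty$ elsewhere.

Let $x^\star$ minimize $F$, and write $F^\star=F(x^\star)$ and $K_\ell=\{F\le\ell\}$. Then
$$
F\ge f\ \text{on }B,\qquad F^\star\le f^\star+\epsilon/2,\qquad F\le\Lambda\ \text{on }\tfrac12B.
$$
In the smooth case, $K_{2\Lambda}$ lies in the interior of $B$. Membership in $K_\ell$ costs at most one query.

**States.** A *state* consists of a level $\ell$, a center $\bar x\in\operatorname{int}K_\ell$ and a positive definite matrix $M$. The level and center lie on a fixed grid of mesh $2^{-O(L)}$.

Let $N$ be the gauge of $K_\ell-\bar x$. Take $W$ with $W^\top MW=I$, and put $n(z)=N(Wz)$. The notation of Section 3.2 now refers to this gauge $n$. Define
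$$
\Psi(\bar x,\ell,M)=\mathbb E\,n(Z)^2,\qquad g=\mathbb E[n^2\nabla n]=\tfrac13\mathbb E[n(Z)^3Z].
$$
By Jensen's inequality, $\Psi$ is nonincreasing in $M$. A state is *regular* if
$$
\Psi\le8,\qquad M\succeq I,\qquad \sup_{x,y\in K_\ell}(x-y)^\top M(x-y)\le R^2,\qquad F^\star+\frac{\epsilon}{20R}\le\ell\le2\Lambda. \tag{2}
$$

**Lemma 4 (Regular states).** *At a regular state, the following hold.*

*(a) The gauge $n$ is $4$-Lipschitz, and $\ell-F^\star\le5R(\ell-F(\bar x))$.*

*(b) We have $M\preceq2^{O(L)}I$, and $N$ is admissible. In the smooth case, $\nabla^2(N^2)$ has norm and Lipschitz constant $2^{O(L)}$ on the unit sphere.*

*(c) We have $|g|\le C$. Write $\Psi(u)=\Psi(\bar x+Wu,\ell,M)$. Then $\Psi(u)\ge\Psi+2\langle g,u\rangle$ on its domain, and $\Psi(u)\le\Psi+2\langle g,u\rangle+C|u|^2$ for $|u|\le1/8$.*

*(d) If $|g|\le R^{-2}$, then $v^\top\bar Hv\le CR^{3/2}$ whenever $\bar x+Wv\in K_\ell$.*

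**Proposition 5 (Records).** *At a regular state, given access to the entries of $W$, one can draw a record of $O(dkL)$ bits. The record defines a symmetric matrix $A$ with $O(L)$-bit dyadic entries, such that:*

*(i) Any entry of $A$ can be recomputed from the record and $\omega$ with $(dL)^{O(1)}$ queries and $O(dL)$ further bits. This computation uses neither $M$ nor $W$.*

*(ii) The record can be coupled with a standard Gaussian $d\times k$ matrix $G$ so that, with probability at least $1-3/R$, we have $A\succeq0$ and $\|W^\top AW-H_G\|_F\le R^{-2}$.*

**Proposition 6 (Progress).** *Suppose that $\frac12\le\Psi\le8$ and that $\widehat H\succeq0$ satisfies*
$$
\operatorname{tr}\widehat H\ge\tfrac12,\qquad\|\widehat H-\bar H\|_F\le\tfrac12\max\{\phi,1/r\}. \tag{3}
$$
*Then*
$$
\log\det(I+r^2\widehat H)\ge\frac{r^2}{32}\qquad\text{or}\qquad\mathbb Eh\big((I+r^2\widehat H)^{-1/2}Z\big)\le\Psi-\frac c{\lambda r}.
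$$

**Lemma 7 (Whitening in small space).** *Let $M\succeq I$ have $O(L)$-bit dyadic entries. There is a matrix $W$ with $W^\top MW=I$ whose entries can each be computed to $O(L)$ bits, using $(dL)^{O(1)}$ reads of entries of $M$ and $O(dL)$ bits of memory.*

**The algorithm.** Start from $(\bar x,\ell,M)=(0,2\Lambda,4dI)$. This state is regular because $K_{2\Lambda}$ lies between $\frac12B$ and $B$. At all times,
$$
M=4dI+r^2\sum_jA_j,
$$
and only the records of the matrices $A_j$ are stored.

In each iteration, compute sample means $\widehat\Psi$ and $\widehat g$ of $n(Z)^2$ and $\frac13n(Z)^3Z$, evaluating the gauge by bisection. These variables have variance $O(d)$. Hence polynomially many samples give errors at most $\zeta$, except with probability $R^{-7}$. Then take the first applicable step below.

1. **Center step**, if $|\widehat g|\ge4\zeta$. Replace $\bar x$ by $\bar x-c_1W\widehat g$, rounded to the grid, where $c_1$ is a small constant.
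2. **Level step**, if $\widehat\Psi\le1$. Let $\Delta=\ell-F(\bar x)$. If $\Delta\le\epsilon/(10R)$, return $\bar x$. Otherwise replace $\ell$ by a grid point in $[F(\bar x)+\Delta/2,\ F(\bar x)+3\Delta/4]$.
3. **Metric step**, in the remaining case. Draw and store a record, which replaces $M$ by $M+r^2A$.

Each iteration draws its new samples from a fresh part of $\omega$. The algorithm aborts if it needs more than $Q$ records or $R^6$ iterations, or if a subroutine exceeds its stated resources.

**Proof of Theorem 2.** The records occupy $O(QdkL)=O(d^{5/3}L^2\lambda^3)$ bits. The main loop calls Lemma 7, which calls Proposition 5(i), which calls only the oracle. The nesting depth is constant, so the query and memory bounds follow.

Put $\beta=d^2L^3$. Call an iteration *sound* if its two estimates have error at most $\zeta$ and, for a metric step, Proposition 5(ii) holds together with
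$$
H_G\preceq\beta(\bar H+R^{-2}I). \tag{4}
$$
By (1) and homogeneity, $\mathbb EH_G=\bar H$. Thus $\operatorname{tr}[(\bar H+R^{-2}I)^{-1}H_G]$ has mean at most $d$, and (4) fails with probability at most $d/\beta$. The probability that an iteration begun at a regular state is ever unsound is therefore at most
$$
1/R+3Q/R+Qd/\beta\le1/10.
$$

*Sound iterations preserve regularity.* A center step has $\langle g,\widehat g\rangle\ge\frac34|\widehat g|^2$. By Lemma 4(c), it lowers $\Psi$ by at least $c\zeta^2$. Lemma 4(b) makes the rounding error negligible for a sufficiently fine grid.

After a level step, the new set $K_\ell-\bar x$ contains one half of the old one. Hence $\Psi\le4(1+\zeta)\le8$. Also $\ell-F^\star\ge\Delta/2\ge\epsilon/(20R)$.

A metric step does not increase $\Psi$, and it occurs only when $|g|\le5\zeta=R^{-2}$. Lemma 4(d) and (4) give, for $x\in K_\ell$,
$$
(x-\bar x)^\top A(x-\bar x)\le\beta(CR^{3/2}+1)+1.
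$$
The level sets only shrink. After at most $Q$ metric steps, the squared diameter in (2) is therefore at most
$$
16d+CQr^2\beta R^{3/2}\le Cd^4L^5R^{3/2}\le R^2 .
$$

*There are few metric steps.* Define
$$
\Psi^\star(\ell,M)=\inf_{x\in\operatorname{int}K_\ell}\Psi(x,\ell,M),\qquad\Xi=(\ell-F^\star)^2\,\Psi^\star(\ell,M).
$$
If $\ell'-F^\star=\theta(\ell-F^\star)$ with $0<\theta<1$, then $K_{\ell'}\supseteq x^\star+\theta(K_\ell-x^\star)$. Hence $\Psi^\star(\ell',M)\le\theta^{-2}\Psi^\star(\ell,M)$, and $\Xi$ never increases.

At a sound metric step, $\Psi\ge1/2$, and Lemma 4(c) gives $\Psi^\star\ge\Psi-2/R\ge1/4$. Thus $2^{-O(L)}\le\Xi\le2^{O(L)}$ just before every such step.

Choose $C_1$ large. By Theorem 1 and Chebyshev's inequality, with probability at least $3/4$,
$$
\|H_G-\bar H\|_F\le\tfrac14\max\{\phi,1/r\}\quad\text{and}\quad\operatorname{tr}H_G\ge\tfrac34 .
$$
Given a sound past and accurate estimates, a metric step is therefore sound and satisfies (3) for $\widehat H=W^\top AW$ with probability at least $1/2$. Call such a step *productive*.

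By Proposition 6, a productive step either raises $\log\det M$ by $r^2/32$, or lowers $\Psi^\star$ by at least $c/(\lambda r)-2/R$. In the latter case it multiplies $\Xi$ by at most $1-c'/(\lambda r)$. Since $0\le\log\det M\le CdL$, the number of productive steps is at most
$$
Q_0=C(dL/r^2+\lambda rL)=O(r\lambda L).
$$
The expected number of metric steps begun before soundness fails is at most $2Q_0$. For large $C_2$, Markov's inequality shows that this number reaches $Q$ with probability at most $1/10$.

*Termination.* By Lemma 4(a), each level step multiplies $\ell-F^\star$ by at most $1-1/(20R)$. There are therefore $O(RL)$ level steps. Between two of them there are $O(\zeta^{-2})$ center steps, so the total number of iterations is less than $R^6$.

With probability at least $4/5$, the algorithm thus returns from a regular state. Lemma 4(a) then gives
$$
f(\bar x)\le\ell\le F^\star+5R\Delta\le f^\star+\epsilon.\qquad\blacksquare
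$$

### 5.1 Geometry of Regular States

**Proof of Lemma 4.** (a) Write $n(z)=\max_a\langle a,z\rangle$, where $a$ ranges over the polar body. For each such $a$,
$$
\Psi\ge\mathbb E\langle a,Z\rangle_+^2=|a|^2/2.
$$
So $n$ is $4$-Lipschitz. Gaussian concentration also gives $\mathbb En^6\le C$.

By (2), the point $y=\bar x+(\bar x-x^\star)/(4R)$ lies in $K_\ell$. Since $\bar x=(4Ry+x^\star)/(4R+1)$, convexity gives $F(\bar x)\le\ell-(\ell-F^\star)/(4R+1)$.

(b) Put $\theta=(\ell-F^\star)/(3\Lambda)\in[2^{-O(L)},1]$. The set $K_\ell$ contains $x^\star+\theta(\frac12B-x^\star)$, a ball of diameter $\theta$. Hence $\|M\|\le R^2/\theta^2$. Together with (a), this gives
$$
|z|/2\le N(z)\le2^{O(L)}|z|.
$$
In the polyhedral case, $K_\ell$ is a polytope. In the smooth case, the implicit function theorem gives
$$
\nabla N(z)=\frac{\nabla F(y)}{\langle\nabla F(y),y-\bar x\rangle},\qquad y=\bar x+\frac z{N(z)}.
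$$
The denominator is at least $\ell-F(\bar x)\ge2^{-O(L)}$. The first two derivatives of $F$, and the Lipschitz constant of its Hessian, are at most $2^{O(L)}$. Differentiating the formula once proves the claim.

(c) The gauge centered at $\bar x+Wu$ is, in whitened coordinates,
$$
n_u(z)=\max_a\frac{\langle a,z\rangle_+}{1-\langle a,u\rangle}.
$$
It is nonnegative and convex in $u$, so $\Psi(u)$ is convex. For almost every $z$, its gradient at $u=0$ is $n(z)\nabla n(z)$. Applying this at each center and integrating by parts gives
$$
\nabla\Psi(u)=\tfrac23\mathbb E[n_u(Z)^3Z].
$$
For $|u|\le1/8$ we have $|n_u-n|\le8|u|n$. Since $|\mathbb E[YZ]|\le\|Y\|_2$ for scalar $Y$, it follows that $|g|\le C$ and $|\nabla\Psi(u)-2g|\le C|u|$.

(d) We have $|v|\le R$, $\partial_vn\le n(v)\le1$ and $|\partial_vn|\le4R$. Therefore
$$
\mathbb E[n^2|\partial_vn|]=2\,\mathbb E[n^2(\partial_vn)_+]-\langle g,v\rangle\le17.
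$$
By Cauchy–Schwarz,
$$
v^\top\bar Hv=2\,\mathbb E[\langle Z,v\rangle\,n\,\partial_vn]\le2\sqrt{17}\,\big(\mathbb E[\langle Z,v\rangle^2|\partial_vn|]\big)^{1/2}\le CR^{3/2}.\qquad\blacksquare
$$

### 5.2 Proof of Theorem 1

Let $h=\sum_jh_j$ be the Hermite decomposition. As in Lemma 4(a), $n$ is $4$-Lipschitz, so $\sum_j\|h_j\|_2^2=\mathbb En^4\le C$. Also $1\le\operatorname{tr}\bar H\le16$, whence $\phi\ge d^{-1/2}$.

Define
$$
\widetilde h(y)=\mathbb Eh\big((y+Z)/\sqrt2\big)=\sum_j2^{-j/2}h_j(y),\qquad\widetilde H=2\nabla^2\widetilde h.
$$
Then $\widetilde H\succeq0$ and $\mathbb E\widetilde H(Z)=\bar H$. Moreover,
$$
\mathbb E\|\widetilde H(Z)\|_F^2=4\sum_jj(j-1)2^{-j}\|h_j\|_2^2\le C.
$$
Put $p=4\lambda$.

**Lemma 8 (Change of weight).** *For every fixed $A\succeq0$ and every random variable $Y$, possibly dependent on $Z$,*
$$
\mathbb E\big[\langle\widetilde H(Z),A\rangle\,|Y|\big]\le C\|Y\|_p\big(\langle\bar H,A\rangle+d^{-2}\|A\|_F\big).
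$$

**Proof.** Let $m$ be the last factor. The nonnegative variable $\langle\widetilde H(Z),A\rangle$ has $L^1$ norm at most $m$ and $L^2$ norm at most $Cd^2m$. By interpolation, its $L^{p/(p-1)}$ norm is at most $m(Cd^2)^{2/p}\le Cm$. Apply Hölder's inequality. $\blacksquare$

**Lemma 9 (The fourth Hermite level).** $\|h_4\|_2^2\le C\lambda^2\phi$.

**Proof.** Let
$$
T_{ijab}=\mathbb E[\widetilde H_{ij}(Z)(Z_aZ_b-\mathbf 1_{a=b})].
$$
Integration by parts gives $T=\frac12\nabla^4h_4$. Hence $T$ is symmetric in all four indices, and $\|T\|_F^2=6\|h_4\|_2^2$.

Let $\sigma$ be the operator norm of $T$ as a $d^2\times d^2$ matrix. By symmetry, it does not depend on how the indices are paired. For symmetric $A,A'$ of unit Frobenius norm,
$$
\langle T,A\otimes A'\rangle\le\mathbb E\big[\langle\widetilde H,|A|\rangle\,|Z^\top A'Z-\operatorname{tr}A'|\big],
$$
where $|A|=(A^2)^{1/2}$. Lemma 8 and Appendix B(i) give
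$$
\sigma\le C\lambda\phi. \tag{5}
$$

Write $Z=(X+X')/\sqrt2$ with $X,X'$ independent standard Gaussians, and put $Y=T(\cdot,\cdot,X,X')$. Since $\mathbb E[X_aX'_b\mid Z]=\frac12(Z_aZ_b-\mathbf 1_{a=b})$,
$$
\|T\|_F^2=2\,\mathbb E\langle\widetilde H(Z),Y\rangle. \tag{6}
$$

Let $T_b$ be the $d\times d^2$ matrix with entries $(T_b)_{i,(j,a)}=T_{ijab}$. Set $S=\sum_bT_bT_b^\top$, so that $\operatorname{tr}S=\|T\|_F^2$. For a positive $\alpha\ge\sigma$, define $D=\alpha I+S/\alpha$. We claim that
$$
\big\|\,\|D^{-1/2}YD^{-1/2}\|\,\big\|_p\le C\lambda. \tag{7}
$$

Conditionally on $X'$, the matrix in (7) is a Gaussian series with coefficients $D^{-1/2}Y_aD^{-1/2}$, where $Y_a=T(\cdot,\cdot,e_a,X')$. Since $D^{-1}\preceq I/\alpha$,
$$
\sum_a(D^{-1/2}Y_aD^{-1/2})^2\preceq VV^\top,\qquad V=\sum_bX'_bV_b,\qquad V_b=\alpha^{-1/2}D^{-1/2}T_b.
$$
By Appendix B(ii), the left side of (7) is at most $C\sqrt\lambda\,\big\|\|V\|\big\|_p$. The coefficients of $V$ satisfy
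$$
\sum_bV_bV_b^\top=D^{-1/2}(S/\alpha)D^{-1/2}\preceq I,\qquad
\sum_bV_b^\top V_b\preceq\alpha^{-2}\sum_bT_b^\top T_b\preceq\frac{\sigma^2}{\alpha^2}I\preceq I.
$$
The bound by $\sigma^2$ uses the pairing $(i,b)$ against $(j,a)$. This is where the symmetry of $T$ is needed. A second application of Appendix B(ii) proves (7).

Since $\widetilde H\succeq0$, we have $\langle\widetilde H,Y\rangle\le\langle\widetilde H,D\rangle\|D^{-1/2}YD^{-1/2}\|$. Equations (6) and (7) and Lemma 8 now give
$$
\|T\|_F^2\le C\lambda\big(\langle\bar H,D\rangle+d^{-2}\operatorname{tr}D\big)\le C\lambda\Big(\alpha+\frac{\phi\|T\|_F^2}{\alpha}\Big).
$$
Choose $\alpha=C'\lambda\phi$ with $C'$ large. This is allowed by (5), and the last term is absorbed into the left side. $\blacksquare$

**Proof of Theorem 1.** The identity $\mathbb EH_G=\bar H$ follows from (1) and homogeneity.

First suppose that $n$ is smooth. For independent uniform unit vectors $t,t'\in\mathbb R^k$, let $m_j=\mathbb E\langle t,t'\rangle^j$. Odd moments vanish, and
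$$
m_2=\frac1k,\qquad m_{j+2}=m_j\,\frac{j+1}{k+j}.
$$
For $k\ge8$, the sequence $j^2m_j$ is nonincreasing over even $j\ge4$. It is therefore at most $48/k^2$ there.

Given $t,t'$, the vectors $Gt,Gt'$ are standard Gaussians with correlation $\langle t,t'\rangle$. The degree-$j$ component of $H$ is $\nabla^2h_{j+2}$. Mehler's formula gives
$$
\mathbb E\|H_G-\bar H\|_F^2=\sum_{j\ge1}(j+1)(j+2)\|h_{j+2}\|_2^2\,m_j\le\frac{12\|h_4\|_2^2}{k}+\frac C{k^2}.
$$
Lemma 9 proves the first estimate.

The Ornstein–Uhlenbeck generator multiplies $h_j$ by $-j$, and $\langle z,\nabla h\rangle=2h$. Thus $\operatorname{tr}H=\sum_j(2-j)h_j$, and
$$
\operatorname{Var}(\operatorname{tr}H_G)=\sum_{j\ge1}(j-2)^2\|h_j\|_2^2\,m_j\le C/k^2.
$$

Now let $n$ be polyhedral. Put $h^\eta(y)=\mathbb E_Oh(Oy)$, where $O$ has a smooth density on $SO(d)$ that concentrates at the identity as $\eta\to0$. This is a smooth squared gauge with the same Gaussian mean as $h$. By (1), its section Hessian is $\mathbb E_O[O^\top H_{OG}O]$ almost surely. Rotations act continuously on Gaussian $L^1$, so this converges to $H_G$ in $L^1$. Fatou's lemma along an almost surely convergent subsequence transfers both estimates. $\blacksquare$

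### 5.3 Proof of Proposition 6

If $\phi<1/r$, then $\|\widehat H\|_F\le2/r$. Using $\log(1+x)\ge x-x^2/2$,
$$
\log\det(I+r^2\widehat H)\ge\log\det\Big(I+\frac{r^2}8\widehat H\Big)\ge\frac{r^2}{16}-\frac{r^2}{32}=\frac{r^2}{32}.
$$

Now suppose that $\phi\ge1/r$. Then $\phi/2\le\|\widehat H\|_F\le3\phi/2$ and $\langle\widehat H,\bar H\rangle\ge\phi^2/2$. The matrix $A=\widehat H/(4\lambda\|\widehat H\|_F)$ satisfies
$$
\|A\|_F=\frac1{4\lambda},\qquad\langle\bar H,A\rangle\ge\frac{\phi}{12\lambda},\qquad(I+r^2\widehat H)^{-1}\preceq(I+A)^{-1}\preceq I-\frac A2 .
$$

For $u\in[0,1]$, put
$$
\Phi(u)=\mathbb E\widetilde h\big((I-uA)^{1/2}Z\big)=\mathbb Eh\big((I-uA/2)^{1/2}Z\big).
$$
Let $\rho_u$ be the density of $\mathcal N(0,I-uA)$ with respect to $\mathcal N(0,I)$. Then
$$
\Phi'(u)=-\tfrac14\mathbb E\big[\langle\widetilde H(Z),A\rangle\rho_u(Z)\big].
$$
With $E=(I-uA)^{-1}-I\succeq0$, we have $\|E\|_F\le1/(2\lambda)$ and
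$$
\log\rho_u(Z)\ge-\tfrac12(Z^\top EZ-\operatorname{tr}E)-\tfrac14\|E\|_F^2.
$$

Let $\nu$ be the Gaussian measure reweighted by $\langle\widetilde H,A\rangle/\langle\bar H,A\rangle$. Since $\phi\ge d^{-1/2}$, Lemma 8 and Appendix B(i) give $\mathbb E_\nu\log\rho_u\ge-C$. Jensen's inequality gives $\mathbb E_\nu\rho_u\ge c$, and hence $\Phi'(u)\le-c\phi/\lambda$.

The Gaussian mean of a convex function increases with the covariance. Therefore
$$
\mathbb Eh\big((I+r^2\widehat H)^{-1/2}Z\big)\le\Phi(1)\le\Psi-\frac c{\lambda r}.\qquad\blacksquare
$$

### 5.4 Proof of Proposition 5

Curvature may be concentrated on walls or in very thin layers, which uniform sampling would miss. We therefore sample a point on each line in proportion to the curvature along that line.

**One sample.** Given $z,\delta$, put $\varphi(s)=h(z+s\delta)+s^2/2$. Its second derivative on $[0,1]$ is the measure
$$
\mu(ds)=ds+\delta^\top\mathsf H_{z,\delta}(ds)\,\delta,
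$$
of total mass $b=\varphi'(1)-\varphi'(0)$. For $\upsilon$ uniform on $[0,1]$, let $s$ minimize
$$
\varphi(s)-(\varphi'(0)+\upsilon b)s \tag{8}
$$
over $[0,1]$. Then $s$ has law $\mu/b$. Define
$$
X=b\,\frac{d\mathsf H_{z,\delta}}{d\mu}(s).
$$
Explicitly, $X=bH/(1+\delta^\top H\delta)$ away from walls, where $H$ is the Hessian at $z+s\delta$. On a wall, $X=bJJ^\top/\langle J,\delta\rangle^2$. Taking $z=Gt$ and $\delta=Gt'$ for a random orthonormal pair gives $\mathbb E[X\mid G]=H_G$.

**The sampling error.** We claim that, for $\Theta\ge1$,
$$
\mathbb E\big[\operatorname{tr}X\,\mathbf 1_{\{\operatorname{tr}X>\Theta\}}\big]\le Cd\,\Theta^{-1/4}. \tag{9}
$$
Here $z,\delta$ are independent standard Gaussians. Reweight the probability space by $\operatorname{tr}X/(2\Psi)$, and put
$$
y=z+s\delta,\qquad \xi=\frac{\delta-sz}{\sqrt{1+s^2}}.
$$
By (1), under the new law $s$ is uniform. Given $s$, the vector $y$ has its Gaussian law reweighted by $\operatorname{tr}H$, and $\xi$ is an independent standard Gaussian. By homogeneity, this reweighting does not change the law of $|y|$.

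Since $n$ is $4$-Lipschitz, $b\le C(1+|y|^2+|\xi|^2)$. Thus $b>\Theta^{1/2}$ has probability at most $Cd\,\Theta^{-1/2}$.

Let $U(y)=dH/d(\operatorname{tr}H)$. This matrix has an eigenvalue at least $1/d$, and $\operatorname{tr}X\le b/(\delta^\top U\delta)$. Given $(s,y)$, the vector $\delta$ is Gaussian with covariance at least $I/2$. So $\delta^\top U\delta<\Theta^{-1/2}$ has probability at most $C\sqrt d\,\Theta^{-1/4}$. This proves (9).

Let $\bar X$ be the mean of $q=R^{24}$ samples with the same $G$ and independent seeds $(t,t',\upsilon)$. We have $\|X\|_F\le\operatorname{tr}X$ and $\mathbb E\operatorname{tr}X\le16$. Truncating at $\Theta=R^{16}$ gives
$$
\mathbb E\|\bar X-H_G\|_F\le\sqrt{16\Theta/q}+Cd\,\Theta^{-1/4}\le R^{-3}.
$$
Hence $\|\bar X-H_G\|_F\le R^{-2}/2$, except with probability $2/R$.

**The record.** Generate a $d\times k$ matrix with independent $\mathcal N(0,M^{-1})$ columns, using $W$. Store its cell in a grid of mesh $2^{-CL}$, together with $\bar x$ and $\ell$. This takes $O(dkL)$ bits. Let $P$ be a uniform point of the cell, with its offset read from $\omega$.

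We have $I\preceq M\preceq2^{O(L)}I$. For large $C$, and with the generation carried out to a larger multiple of $L$ bits, the law of $P$ is within $1/(2R)$ of the exact Gaussian law in total variation. We may therefore couple so that $P=WG$ outside an event of that probability.

Now form the same samples in the original coordinates. That is, use $N^2$ in place of $h$ and the segments $Pt+sPt'$, with seeds read from $\omega$. The function $\varphi$ is unchanged. Each resulting matrix $X_0$ satisfies $W^\top X_0W=X$, and its definition involves only $\bar x$, $\ell$, $P$ and the seed.

**Recomputing an entry.** Bisection along a ray evaluates $N$ to $O(dL)$ bits with $O(dL)$ queries. The query points are determined by the record, $\omega$ and a bounded number of $O(dL)$-bit scalars. Their coordinates need not be stored.

For a large constant $C$, put $\eta=2^{-CdL}$. Except with probability $1/(2R)$, all $q$ samples have the following properties, where now $z=Pt$ and $\delta=Pt'$.

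- The segment lies in the region $\eta\le|y|\le1/\eta$.
- In the polyhedral case, $|\langle J,\delta\rangle|\ge\eta$ for every jump $J$. Distinct wall crossings are at parameter distance at least $\eta$ from one another and from the endpoints. The sampled $s$ is either a crossing or at distance at least $\eta$ from all crossings.

The first property is a Gaussian tail and small-ball estimate. For the second, there are $2^{O(dL)}$ jumps, each an $O(L)$-bit integer vector divided by an $O(L)$-bit integer. Parallel jumps define the same hyperplane, and nonparallel jumps make an angle of at least $2^{-O(L)}$. Apply Gaussian small-ball bounds and a union bound to
$$
\langle J,\delta\rangle,\quad\langle J,z\rangle,\quad\langle J,z+\delta\rangle,\quad\langle J,z\rangle\langle J',\delta\rangle-\langle J',z\rangle\langle J,\delta\rangle,
$$
where $J,J'$ are nonparallel in the last expression. This gives the separation of crossings. The assertion about $s$ follows because the nonatomic part of $\mu/b$ has density at most $1+2^{O(L)}|\delta|^2$.

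On this event, finite differences compute the endpoint slopes. Ternary search on the strongly convex function (8) then locates $s$ to any fixed power of $\eta$.

In the smooth case, second differences give an entry of the Hessian and its quadratic form on $\delta$, by Lemma 4(b). In the polyhedral case, take first differences at the parameters $s\pm\eta/2$. They detect whether $s$ is a crossing, and give the required coordinates and directional derivatives of $\nabla N$ on both sides.

In either case, $O(dL)$-bit arithmetic computes an entry of $X_0$ to within $R^{-4}$. Define $A$ by averaging these computed entries symmetrically, rounding to $O(L)$ bits, and adding a dyadic multiple of $I$ of size $O(dR^{-4})$ that dominates the errors.

The computation is deterministic given the record and $\omega$, so it returns the same entry every time. On the good event, $A\succeq0$, and its entries have size $2^{O(L)}$ by Lemma 4(b) and the regularity bounds above (in the polyhedral case, by Markov's inequality for $\operatorname{tr}\bar X$, whose negligible failure probability we include in the good event). Since $\|W\|\le1$, the numerical error in $W^\top AW$ is at most $R^{-2}/2$ in Frobenius norm. The failure probabilities sum to at most $3/R$. $\blacksquare$

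## Appendix A. Linear Algebra in Small Space

**Proof of Lemma 7.** Let $E$ be an integer matrix of order at most $d$ with $O(L)$-bit entries. Its determinant has $O(dL)$ bits.

Fix a prime $\pi>d$. Repeated matrix–vector products compute $\operatorname{tr}E^j\bmod\pi$ for all $j\le d$, using $O(d)$ residues. Newton's identities then give $\det E\bmod\pi$. Process the first $O(dL)$ primes above $d$ one at a time, and combine the residues by the Chinese remainder theorem. This computes $\det E$ with polynomially many entry reads and $O(dL)$ bits.

Let $M_{[j]}$ be the leading $j\times j$ block of $M$. Take the $j$th column of $W$ to be
$$
\frac{M_{[j]}^{-1}e_j}{\sqrt{(M_{[j]}^{-1})_{jj}}},
$$
padded with zeros. These columns are orthonormal for $M$. By Cramer's rule, each entry is determined by a bounded number of minors of $M$. $\blacksquare$

## Appendix B. External Probabilistic Tools

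Besides standard facts on Hermite expansions and Gaussian concentration, we use two inequalities.

(i) **Gaussian hypercontractivity** (Janson, 1997). For symmetric $A$ and $p\ge2$,
$$
\|Z^\top AZ-\operatorname{tr}A\|_p\le Cp\|A\|_F.
$$

(ii) **Matrix Gaussian series** (Tropp, 2012). Let $A_i$ be fixed $d_1\times d_2$ matrices, let $\xi_i$ be independent standard Gaussians, and put $v=\max\{\|\sum_iA_iA_i^\top\|,\|\sum_iA_i^\top A_i\|\}$. Then
$$
\mathbb P\Big(\Big\|\sum_i\xi_iA_i\Big\|\ge u\Big)\le(d_1+d_2)e^{-u^2/(2v)}.
$$
In particular, the $L^p$ norm of $\|\sum_i\xi_iA_i\|$ is at most $C\sqrt{v\,(p+\log(d_1+d_2))}$.
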